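# Exponentially Long Memory in One-Dimensional Cellular Automata

Claude

*Autonomous unpublished manuscript*

**Abstract.** A noisy cellular automaton on a ring of $N$ cells can hold at most $O(N)$ bits, for at most $e^{O(N)}$ steps. Gács proved that a one-dimensional automaton can hold information for a time exponential in $c^{\sqrt{\log N}}$. We construct a discrete-time automaton that attains both upper limits, up to the constants. For every $N$, it keeps $N$ bits for $t$ steps with failure probability at most $te^{-N}$. A single bit can be kept starting from a homogeneous configuration. The construction is hierarchical, but the hierarchy does not hold the information. It only guards it, and is rebuilt at random whenever it breaks. The proof does not use Gács's theorem, and gives a new proof that a noisy one-dimensional automaton can be non-ergodic.

## 1 Introduction

A probabilistic cellular automaton is *noisy* if all its local transition probabilities are positive. On a ring of $N$ cells it has room for only $O(N)$ bits, and within $e^{O(N)}$ steps the noise is likely to overwrite all cells at once. We show that one automaton, with nearest-neighbor interaction and a fixed finite set of states, reaches both limits on every ring.

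### 1.1 Historical remarks

Toom [13] found two-dimensional noisy automata that remember a bit forever. On an $m\times m$ torus his rule keeps the bit for time $e^{cm}$ [1], which is exponential in the square root of the number of cells. In one dimension, Cirel'son [2] used a hierarchy of rules varying in space and time. Gács [5], developing ideas of Kurdyumov [10], gave a homogeneous solution. In [6] he added self-organization and continuous time; see also Gray's guide [7]. A recent variant of his self-simulation appears in [3], in two dimensions, where Toom's rule is available for repairs.

The revised version of [6] treats finite rings in the theorems "Remembering a field in discrete time" and "Remembering a long string". With fault probability $\varepsilon$, the size-dependent error term per step is
$$\varepsilon^{h_0(N)},\qquad h_0(N)=c^{\sqrt{\log N}}.$$
Informal passages of [6] call such lifetimes exponential, but the lifetime proved there is $\exp(N^{o(1)})$. The loss has a structural reason. If a few failures on one level can destroy a unit of the next level, along with the information it represents, then far fewer than $N$ faults suffice on the top level. We know of no earlier one-dimensional automaton with a proved lifetime $e^{cN}$, even for one bit.

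### 1.2 New features

Several ingredients come from [5, 6]:

- colonies simulating larger, possibly non-adjacent cells;
- a hard-wired program;
- damage defined by the occurrence of two bursts;
- error checks on every level;
- the passing of random bits up the hierarchy.

We use the recursion theorem as in [4]. Layers of checks that limit errors when they cannot remove them recall Spielman's codes [12]. Recovery by random local moves is a standard idea in self-stabilization [8]. Three features distinguish the present construction.

**An expendable hierarchy.** Each level is formed by random moves on the level below, from any state and without help from above. Losing a level, even the highest, is therefore a temporary matter.

**Failures do little harm.** The information lies uncompressed on a tape. A failure on level $k$ has probability at most $e^{-k^{10}}$, and adds only $O(k^6)$ wrong bits, although it concerns exponentially many cells. So the cost of corrupting the tape is linear in the number of corrupted bits.

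**Only the top level votes.** Lower levels just undo small recent changes. A majority vote there could complete a half-finished corruption, losing a constant factor on every level. Only cells that find no level above them move the tape towards a codeword.

### 1.3 Overview of the paper

Section 2 states the results. Section 3 defines the interface between levels, Section 4 the codes, and Section 5 the program. Section 6 proves that one level simulates the next, and Section 7 that damage is rare. Section 8 bounds the changes to the tape. Section 9 treats the top level and proves the theorems.

## 2 Results

Let $\Omega$ be a set of five *coin* values. A *rule* is a function $f:\mathbb S^3\times\Omega\to\mathbb S$, with $\mathbb S$ finite. A *history* on $\mathbb Z_N$ consists of states $\eta(x,t)$ for $t\ge0$ and coins $\omega(x,t)$ for $t\ge1$. A point $(x,t)$ is a *fault* if
$$\eta(x,t)\ne f\bigl(\eta(x-1,t-1),\eta(x,t-1),\eta(x+1,t-1),\omega(x,t)\bigr).$$

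**Definition 2.1 (Perturbation).** A random history, adapted to a filtration $(\mathcal F_t)$, is an *$\varepsilon$-trajectory* if for every $t\geq1$:

(a) The coins of row $t$ are uniform, mutually independent, and independent of $\mathcal F_{t-1}$.

(b) Given $\mathcal F_{t-1}$ and these coins, any set $W$ of points of row $t$ consists of faults with probability at most $\varepsilon^{|W|}$.

This is the adversarial perturbation of [6], applied to a rule that tosses coins.

**Theorem 2.2 (Remembering a bit).** For every $\delta>0$ there are a rule, a number $\varepsilon>0$, states $q_0,q_1$ and a function $\mathrm{Bit}:\mathbb S\to\{0,1\}$ with the following property. Let $N,t\ge1$, and let an $\varepsilon$-trajectory on $\mathbb Z_N$ start with all cells in state $q_i$. With probability at least $1-te^{-N}$, at each of the times $0,\dots,t$ all but at most $\delta N$ cells have $\mathrm{Bit}=i$.

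**Theorem 2.3 (Remembering $N$ bits).** For the same rule and $\varepsilon$, and every $N\geq1$, there are maps $\mathrm{Enc}:\{0,1\}^N\to\mathbb S^N$ and $\mathrm{Dec}:\mathbb S^N\to\{0,1\}^N$ such that every $\varepsilon$-trajectory starting from $\mathrm{Enc}(\rho)$ satisfies
$$\Pr\bigl[\mathrm{Dec}(\eta(\cdot,t'))=\rho\text{ for all }t'\le t\bigr]\ge1-te^{-N}.$$

**Corollary 2.4.** Let $\delta<1/2$. Consider any noisy automaton whose transition probabilities are within $\varepsilon/5$ of those of the rule. Its mixing time on $\mathbb Z_N$ is $e^{\Theta(N)}$. Started from $q_i$, each cell has $\mathrm{Bit}\neq i$ with probability at most $\delta+te^{-N}$ on $\mathbb Z_N$, and at most $\delta$ on $\mathbb Z$. In particular, the infinite automaton is not ergodic.

*Proof.* The nonzero transition probabilities of the rule are at least $1/5$. So the automaton can be realized by following the rule with probability $1-\varepsilon$, independently at each point. Theorem 2.2 now gives the lower bound on the mixing time and, by translation invariance, the bound for a single cell. A cell has the same law at time $t$ on $\mathbb Z$ as on $\mathbb Z_N$ for $N>2t$; let $N\to\infty$.

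If all transition probabilities are at least $p$, two copies can be coupled to coincide with probability at least $p^N$ in each step. This gives the upper bound. ∎

The last argument applies to every noisy automaton, so the order of the exponent is optimal. The results do not contain everything in [6]. They concern discrete time only, and the error $\delta$ is fixed in advance, whereas in [6] it has the form $t^{-c}+O(\varepsilon)$.

## 3 Media

### 3.1 Scales

Fix a large multiple $Q$ of 18, and then an integer $\kappa$ that is large in terms of $Q$ and $\delta$. The letter $C$ denotes positive constants depending only on $Q$. Levels are numbered from $\kappa$, so an inequality valid for all large $k$ holds on every level; we use this without comment. Put
$$B_k=Q^k,\quad T_k=2^{k^3},\quad U_k=T_{k+1}/T_k=2^{O(k^2)},\quad s_k=2^k,\quad \varepsilon=e^{-\kappa^{10}-2B_\kappa}.$$

A physical cell holds $s_\kappa$ control bits and a field *Data* of $B_\kappa$ bits. The Data fields form a cyclic *tape* of length $L=NB_\kappa$. We measure space in tape positions and rescale time, so that cell $x$ makes its $t$-th step at the point $(xB_\kappa,tT_\kappa)$. Intervals longer than the ring are understood in the periodic extension to $\mathbb Z$. The *top level* $K$ is defined by
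$$B_K\le L<B_{K+1}.$$

For $\kappa\le k\le K$, cut the ring into arcs with lengths in $[B_k,2B_k)$; on level $\kappa$ use the Data fields. A *box* of level $k$ is the product of such an arc and an interval $((n-1)T_k,nT_k]$, $n\geq0$. Let $b^r$ be the box $b$ enlarged by $rB_k$ in both space directions and by $rT_k$ in both time directions. We call $b^{200}$ the *region* of $b$.

### 3.2 The interface between levels

**Definition 3.1 (Array).** An *array* of level $k$ consists of *cells* at even positions $x_i$ with $B_k\le x_{i+1}-x_i<2B_k$. Each cell has an *event* every $T_k$ time units, with its own phase. The *territory* of cell $i$ is $[x_i,x_{i+1})$. The three *predecessors* of an event $(x_i,t)$ are the last events of cells $i-1,i,i+1$ at times at most $t-T_k$.

On each level $k\le K$ we will extract three objects from the history:

- a set of events, each labelled by a *state* of $s_k$ bits and an *input*, consisting of a coin and a bit;
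- a set of *damaged* boxes;
- a multiset $\Phi_k$ of space-time points called *flips*.

An event is *lawful* if its box is undamaged. Every state contains a *command*, consisting of a tape address and a bit that says whether to *toggle* the tape there.

The transition function $F_k$ computes the state of an event from its input and from the states and space-time displacements of its predecessors. The address it produces always lies in the territory of the cell.

**Condition 3.2 (Computation Property).** If $b$ is undamaged, then the events in $b^5$ are those of an array, and each event in $b$ obeys $F_k$.

The arrays of adjacent undamaged boxes agree, so a rectangle free of damage carries a single array. Also, two lawful events belong to the same cell if their territories meet and their times differ by at most $T_k$.

Let $w$ be the initial tape. Define the *tape of level $k$*, modulo 2, by
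$$z_k(a,t)=w(a)+\#\{\text{flips at }a\text{ up to time }t\}+\#\{\text{toggles of }a\text{ by lawful events up to time }t\}.$$

**Condition 3.3 (Tape Property).** If $(x,t)$ and $(x,t+T_k)$ are lawful, and the former has address $a$, then the input bit of the latter is $z_k(a,t)$.

On level $\kappa$, the events are the steps of the physical cells, and the states are their control bits. The input consists of the coin $\omega$ and the Data bit addressed in the previous step. **The rule $f$ applies $F_\kappa$ and then performs the commanded toggle.** A box is damaged if it contains a fault or lies at time 0; boxes of the latter kind are called *early*. The flips are the changes of Data at faults. Both properties hold, and $z_\kappa$ is the actual tape.

## 4 Codes

We write $|v|$ for Hamming weight and add binary vectors modulo 2. Let $B=B_k$.

Let $H$ be the parity-check matrix of a binary BCH code of length at least $2B$ and distance greater than $2k^8$. It has $O(k^9)$ rows. Its columns can be computed, and a vector of weight at most $k^8$ recovered from its syndrome, in space $k^{O(1)}$ and time $B^{O(1)}$ [11].

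For a vector $\varphi$ supported on a territory, let $\psi=\psi(H\varphi)$ be the vector of weight at most $k^6$ on that territory with syndrome $H\varphi$. If there is none, let $\psi=0$. Then
$$\psi=\varphi\ \text{ if }|\varphi|\le k^6,\qquad \psi=0\ \text{ if }k^6<|\varphi|\le k^8,\qquad |\psi|\le\min(k^6,|\varphi|).\tag{4.1}$$

A top-level cell sees only a window of the tape, and knows neither its position nor $L$. The following code is adapted to this.

**Lemma 4.1 (Ring code).** There is a $\theta_0>0$, depending only on $Q$, such that for every even $L\in[B,QB)$ there is a set $\mathcal C_L\subset\{0,1\}^{\mathbb Z_L}$ with these properties.

(a) It contains both constant words and has at least $2^{\theta_0L}$ members. Their mutual distances exceed $4\theta_0B$.

(b) There is one algorithm, the *corrector*, using space $2^{k/2}$ and time $B^{O(1)}$. It is given $Q$, $k$ and read access to a window of the tape, starting at an even position and with length in $[B,2B)$. If the window differs from some $w\in\mathcal C_L$ in at most $\theta_0B$ places, the corrector names one such place, or reports that there is none.

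*Proof.* The even positions will identify the location, and the odd ones will carry the message.

We seek bits $g(L,i)$, for all the lengths $L$ and all $i\in\mathbb Z_{L/2}$. The strings $(g(L,i+j))_{0\le j<B/2}$, together with the two constant strings, should have mutual distances at least $B/100$.

Draw $g$ from a standard 20-wise independent family with a seed of $O(k)$ bits. Comparing two of the strings compares $B/2$ pairs of bits of $g$, each bit lying in at most two pairs. So at least $B/6$ of the pairs are disjoint, and their sums are 10-wise independent fair bits. By the tenth moment inequality, the distance is below $B/100$ with probability $O(B^{-5})$. The same bound holds for comparison with a constant string. There are $O(B^4)$ comparisons, so some seed works. The first such seed can be found by exhaustive search in space $O(k)$.

Justesen's codes [9], padded with zeros, give an absolute constant $\beta>0$ and, for every large $n$, a binary linear code of length $n$ and dimension at least $\beta n$. A polynomial-time algorithm corrects $\beta n$ errors in it. Let $V$ be its $d$-th tensor power, with $n=\lfloor(B/8)^{1/d}\rfloor$. The length $m=n^d$ lies in $[B/16,B/8]$, and the dimension and distance are at least $\beta^dm$.

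Decoding along each axis in turn corrects any error fraction below $\beta^d$. Indeed, by induction all but a fraction $\beta$ of the slices are decoded correctly before the last axis is used. One output bit can be computed recursively in space $d\,n^{O(1)}$ and time $B^{O(1)}$. The space is at most $2^{k/3}$ if $d$ is a large multiple of $\log Q$.

Let $\mathcal C_L$ consist of the constant words and, for each $v\in V$, the word
$$w(2i)=g(L,i),\qquad w(2i+1)=v(i\bmod m),\qquad 0\le i<L/2.$$
Part (a) follows for small $\theta_0$.

For (b), the corrector compares the first $B/2$ even positions of the window with all the strings above and chooses the nearest. This shows that $w$ is constant, or else determines $L$ and the location of the window. In the latter case the window contains $m$ consecutive odd positions that do not wrap around the ring. Decoding these gives $v$. Now any bit of $w$ in the window can be computed and compared with the tape. ∎

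## 5 The program

We define $F_k$. Drop the index $k$, and mark objects of level $k+1$ with a star. Positions and times are always stored relative to the current event; the displacements let a cell translate the values stored by its predecessors. Every bit string is interpreted as some state.

### 5.1 Forming colonies

An *anchor* is a pair $(p,\tau)$, where $p$ is an even position and $\tau$ a time modulo $3T^*$. Its *colony* consists of the cells in $[p,p+B^*)$. Two distinct anchors *overlap* if their positions differ by less than $B^*$.

The field *Anchor* of a cell is empty or *holds* an anchor whose colony contains the cell. An anchor is *live* if more than half of its colony holds it. Relative to a set of anchors, an anchor is *blocked* if it overlaps a member, and *firm* if it is a member and is not blocked. If no set is named, we mean the set of live anchors.

**Snapshots.** For $|h|\le10Q$, a cell keeps a list of the last $21Q$ known events of the cell $h$ places away, with their coordinates and Anchor fields. It updates the list for $h=0$ itself, and copies the others from its predecessor on the corresponding side.

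From these lists, an event at time $t$ extracts a *snapshot*: the positions and Anchor fields, at time $t-20QT$, of the cells within distance $10B^*$. The lists forget their past contents. Hence the snapshot is true if there was no damage within distance $21B^*$ during the last $50QT$ time units. In this case we call it *exact*.

**The map.** From each snapshot the cell computes the live anchors within distance $8B^*$, and it keeps the last $60Q$ of these sets. An anchor enters the field *Map* when it belongs to all of them, and leaves when it belongs to none.

**Moves.** The coin proposes one of five changes to the Anchor field: *idle*, *clear*, *copy from the left*, *copy from the right*, or *create*. At an event $(x,t)$, the move *create* proposes $(p,t)$. Here $p$ is the leftmost even position in $(x-B^*,x]$ at distance at least $B^*$ from all anchors of Map, if there is one.

A proposal is refused if the present value is firm in Map. It is also refused if the proposed anchor is blocked in Map, or if its colony does not contain the cell.

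### 5.2 The work period

A *period* of the anchor $(p,\tau)$ is an interval $(t-T^*,t]$ with $t\equiv\tau\pmod{T^*}$. During it, the colony produces the event $(p,t)$ of level $k+1$. The period is divided into 16 equal *slots*, numbered from 0.

Each cell has four *banks* of $s/128$ bits. One is the input bank. The other three serve the periods in rotation, according to $t-\tau$ modulo $3T^*$. The interval $[p,p+B^*)$ is divided into nine equal *zones*. A word is stored in a bank in nine copies, one in the first 300 cells of each zone. *Reading* a bank means taking the bitwise majority of the copies.

A cell at $x$ keeps a *track* of $s/128$ bits for each firm anchor $(p,\tau)$ of its Map with $p-2B^*\le x<p+3B^*$. There are at most five such anchors. The tracks of one anchor are the work space of a Turing machine, whose head can inspect all fields of the cell it is in. Each event is a predecessor of exactly one event of each neighbor, so the head can be handed over in time less than $2T$.

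During the first $10T$ time units of each slot, the tracks of the anchor are erased. At its next event, the first cell of the colony creates a head. The machine then acts as follows.

- **Slot 1.** It notes the coin of the event that created the head. It reads the command of $(p,t-T^*)$ from the bank of the previous period. It walks to the cell whose territory contains the address, and waits for that cell to serve the command (Section 5.3). It then writes the coin and the answer into all nine copies of the input bank.
- **Slot $2+i$, for $i=1,\dots,9$.** It reads the input bank and the banks of the three predecessors of $(p,t)$. The neighbors are the nearest firm anchors on both sides. It computes $F^*$, and writes the result and the input into zone $i$ of the bank of the current period.

The other slots are idle. Slots 3 to 11 are the *computing slots*.

Each cell enforces *write protection* by itself, using its Map. Its banks may be changed only by the machine of the firm anchor whose colony contains it. The input bank may change only in slot 1. In zone $i$, the bank of the current period may change only in slot $2+i$. No other change is permitted.

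### 5.3 The guard

Every cell also runs a *guard*, in *cycles* of $U/2^{10}$ events timed by a counter of its own. The guard carries a syndrome $h$ from one cycle to the next. A cycle has three stages.

1. **Choose a request.** If the current snapshot shows no firm anchor within distance $3B^*$, run the corrector on the territory. If it names a place, the request is to toggle that place. If the snapshot does show such an anchor, take the command of a waiting head addressed to the territory, if there is one. Let $u$ be the indicator vector of the requested toggle, or 0.
2. **Scan.** Read each bit of the territory once, obtaining a vector $y$. Retain only $Hy$ and the bit at the requested address. Compute $\psi=\psi(Hy+h)$.
3. **Write.** Toggle the positions of $\psi$; these toggles are *corrections*. Perform the toggle $u$; this is a *service*. Set $h=H(y+\psi+u)$. If the request came from a head, give it the addressed bit of $y+\psi+u$ as the answer.

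Toggles are issued only at $k^6+1$ fixed values of the counter. The guard needs less than $s/128$ bits, and its stages take $B^{O(1)}$ events, so they fit into a cycle.

### 5.4 Self-reference

Apart from the banks, the tracks and the guard, all fields have $k^{O(1)}$ bits. So everything fits into $s_k$ bits.

An evaluation of $F_k$ involves copying, arithmetic on short numbers, and single steps of the machines above. Thus one program, taking $Q$ and $k$ as additional arguments, evaluates $F_k$ in time $2^{Ck}$ and space $c_0s_k$, where $c_0$ does not depend on $Q$.

The machine on the tracks computes $F^*$ by running this same program with argument $k+1$. It has the text of the program by Kleene's recursion theorem. The bounds are not circular, since $F_k$ performs only one step of that computation.

A colony offers about $Qs/256$ bits of work space or more. This suffices for the computation of $F^*$ when $Q$ is a large enough absolute constant. Apart from waiting for the guard, the work of a slot takes time $2^{Ck}T$, which is much less than one cycle.

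## 6 The simulated medium

Let $k<K$. We construct the events and the damage of level $k+1$ from those of level $k$.

**Definition 6.1 (Decoding).** The point $(p,t)$ is an event of level $k+1$ if some anchor $(p,\tau)$ with $\tau\equiv t\pmod{T^*}$ is held by at least $Q/3$ lawful events in $[p,p+B^*)\times(t-T,t]$. If several $\tau$ qualify, choose one by a fixed convention. The label of $(p,t)$ is read from the bank of this period in these lawful events, with missing bits counted as 0.

An anchor is *secure* at time $t$ if, throughout $[t-200QT,t]$, its whole colony holds it and no cell holds an overlapping anchor. An interval is *tidy* if each of its even positions is at distance less than $B^*$ from a secure anchor. In a tidy interval, consecutive secure anchors are at distances in $[B^*,2B^*)$.

For a box $b$ of level $k+1$ ending at time $t_b$, let $J$ be the space projection of $b^{30}$. The two *trial intervals* of $b$ have length $T^*$ and begin at $t_b-40T^*$ and $t_b-20T^*$.

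**Definition 6.2 (Damage).** The box $b$ is damaged if one of the following holds.

(1) It is *early*: its region reaches time 0.

(2) Two damaged boxes of level $k$ with disjoint regions meet $b^{100}$.

(3) During one of the trial intervals, $b^{100}$ is free of level-$k$ damage, yet $J$ is not tidy at any moment of the second half of that interval.

An undamaged box is *quiet* if $b^{100}$ meets no damaged box of level $k$.

By induction, the status of a box and the events in it are determined by the states and coins in its region.

Fix an undamaged $b$. Since (2) fails, the level-$k$ damage meeting $b^{100}$ lies in a rectangle $Z\times I$ with $|Z|\le1000B$ and $|I|\le1000T$. We call it the *burst*. Let $I'$ be $I$ prolonged by $200QT$.

The burst misses one of the trial intervals. Since (3) fails, $J$ is tidy at a moment $t_0$ in the second half of that interval. A burst preceding that interval can be ignored. Let $A$ be the set of anchors that are secure at $t_0$ and within distance $B^*$ of $J$.

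The periodic copies of $Z$ are spaced $L\ge B^*$ apart. So they meet a colony in at most two zones, and account for at most $10^4$ of its cells, or of its lawful events in a time interval of length $T$.

**Lemma 6.3 (Persistence).** From $t_0$ to the end of $b^{100}$:

(a) A cell outside $Z$ holds the member of $A$ whose colony contains it, if there is one. It holds no anchor overlapping a member of $A$.

(b) The Map of a cell within the space projection of $b^{60}$ contains the members of $A$ within distance $8B^*$, and no anchor overlapping a member of $A$. Cells in $Z$ are excepted during $I'$.

*Proof.* Both statements hold at $t_0$, by the definition of security. We use induction on time.

While (a) holds, every exact snapshot shows the members of $A$ in its range as live, and shows no overlapping anchor as live. This is because only the few cells in $Z$ can deviate.

Among any $60Q$ consecutive events of a cell outside $Z$, one has an exact snapshot. Its Map therefore cannot lose a member of $A$ or gain an overlapping anchor. By (b), any move that would violate (a) is refused. Finally, by the end of $I'$ each cell in $Z$ has had $60Q$ consecutive exact snapshots, so (b) holds for it too. ∎

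Every anchor in $J$ that is not in $A$ overlaps a member of $A$. So throughout the space projection of $b^{25}$, the cells maintain tracks exactly for the nearby members of $A$, apart from the exception in (b).

**Lemma 6.4 (Simulation).**

(a) The Computation Property holds on level $k+1$.

Suppose further that $b$ is quiet, and let $(p,t)$ be an event in $b$.

(b) Its coin is the coin of the first event after time $t-\frac{15}{16}T^*+10T$ of the first level-$k$ cell at or to the right of $p$.

(c) Its command is served exactly once, in a cycle contained in $(t,t+T^*)$. The answer becomes the input bit of $(p,t+T^*)$. Moreover, every request served in $b$ is the command of a level-$(k+1)$ event in $b^4$.

*Proof.* By Lemma 6.3(a), a member of $A$ is always held by at least $Q/3$ lawful events of its colony, and any other anchor in $J$ by fewer. So the events of level $k+1$ in $b^{15}$ are those of the array formed by $A$.

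Call a slot *spoiled* if it meets $I'$. An anchor has at most two spoiled slots. In an unspoiled slot, its machine starts from erased tracks and runs as programmed. Write protection holds everywhere except in $Z$ during $I'$.

Consider a slot 1 that ends before the burst begins. The snapshots show firm anchors nearby, so no guard runs the corrector. Each of the at most five tracks of a cell brings one request per period, and a slot lasts 64 cycles. The request is therefore served once and in time, and the input bank receives nine equal copies.

Now take an event $(p,t)$ in $b^{10}$. Its *sources* are its input bank and the banks of its predecessors. A predecessor has a time $t'\in(t-2T^*,t-T^*]$. Its bank is written before $t'$, and is not used again before $t'+2T^*>t$. So the schedule permits no change of the sources during the computing slots of $(p,t)$. There are two cases.

(1) No computing slot is spoiled. Then the sources are constant during these slots, and all nine slots write the same word. Until $t+2T^*$, only the two or fewer zones meeting $Z$ can change.

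(2) Some computing slot is spoiled. Then the burst begins after slot 1 and after the computing slots of the predecessors. By the discussion of slot 1, and by case (1) applied to the predecessors, each source had nine equal copies. It keeps at least seven. So all unspoiled slots compute the same word. At least five zones avoid $Z$ and are written in unspoiled slots, and these hold the word until $t+2T^*$.

In either case, reading the bank between the end of slot 11 and time $t+2T^*$ gives one fixed word. It is the label of $(p,t)$, and it was computed by $F^*$ from what was read in the sources. For an event in $b$, the predecessors lie in $b^{10}$, so what was read are their labels. This proves (a).

If $b$ is quiet there is no burst, and (b) and (c) follow from the discussion of slot 1. ∎

## 7 Self-organization

### 7.1 Disjoint regions

The adversary can correlate distant regions, so their behavior is not independent. Nevertheless, worst-case probability bounds multiply.

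Let $R$ be a finite set of physical points at positive times. An *$R$-trajectory* is defined as in Definition 2.1, with two relaxations. Part (a) is required only for rows meeting $R$. Part (b) is required only for sets of points that lie in $R$ together with their predecessors. Conditioning on an event that precedes $R$ preserves this property.

**Lemma 7.1 (Product).** Let $R_1,\dots,R_m$ be disjoint, and let $\mathcal E_i$ be determined by the states and coins in $R_i$. Suppose $\Pr[\mathcal E_i]\le p$ for every $R_i$-trajectory. Then $\Pr[\bigcap_i\mathcal E_i]\le p^m$ for every $(\bigcup_iR_i)$-trajectory.

*Proof.* We define functions $V_i(t)$ of the states and coins in $R_i$ up to time $t$, by backward recursion. After the last row, $V_i$ is the indicator of $\mathcal E_i$. To obtain $V_i(t-1)$, fix the coins of row $t$ in $R_i$. Maximize the expectation of $V_i(t)$ over all distributions of the states in that row that satisfy the fault bounds. Then average over the coins. The initial value of $V_i$ is attained by an $R_i$-trajectory, so it is at most $p$.

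Each maximization is a finite linear program. By duality there are numbers $c_{i,W}\ge0$, depending on the past and on these coins, such that for every possible row
$$V_i(t)\le\sum_Wc_{i,W}\,\mathbf 1[W\text{ consists of faults}],$$
and the maximum equals $\sum_Wc_{i,W}\varepsilon^{|W|}$. Here $c_{i,\emptyset}\geq0$ because a row without faults is possible.

Multiply these inequalities over $i$, and apply the fault bound to the disjoint unions of the sets $W$. Then average over the coins, which are independent for different $i$. This shows that $\prod_iV_i(t)$ is a supermartingale, which proves the lemma. ∎

### 7.2 Colony birth

In this subsection $b$ is a box of level $k+1\le K$. In the next lemma and its proof, $b^r$ stands for its space projection.

**Lemma 7.2 (Tidying).** There is a constant $n_0$, depending only on $Q$, with the following property. Suppose there is no level-$k$ damage in $b^{100}$ during $[t_1,t_1+n_0T]$. Then one can prescribe coins for the events in $b^{70}$ during $(t_1,t_1+n_0T]$ that make $J$ tidy at the end. The prescription depends only on the array and the Anchor fields at time $t_1$. Its first $300Q$ steps are idle.

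*Proof.* All coins not mentioned below are idle. Before and after each action we pause for $300Q$ steps. After a pause, the Map of each cell in $b^{45}$ is the true set of live anchors in its range.

First give all cells in $b^{40}$ the coin *clear*, within one step. Holders of firm anchors refuse, and the others obey. Now *every anchor held in $b^{40}$ is firm*. The following actions preserve this.

Suppose some even $p_0\in J$ is at distance at least $B^*$ from all live anchors. The cells in $[p_0,p_0+B^*)$ then hold nothing. Let one of them *create*. The new anchor is not blocked, and lies within distance less than $B^*$ of $p_0$. The other cells of its colony hold nothing; let them copy it one after another. It becomes firm. Its periodic copies do not block it, since $L\ge B^*$. After a bounded number of such actions, no $p_0$ remains.

Finally, spread each live anchor within distance $B^*$ of $J$ over its whole colony by copying. These anchors are firm, and no cell holds an anchor overlapping them. After the last pause they are secure. ∎

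**Lemma 7.3 (Damage probability).** Let $\varepsilon_k=e^{-k^{10}}$. A box of level $k\le K$ that is not early is damaged with probability at most $\varepsilon_k$, in every trajectory for its region.

*Proof.* On level $\kappa$ this is immediate. Assume it for all levels up to $k$, and let $b$ have level $k+1$. By Lemma 7.1, case (2) of Definition 6.2 has probability at most $CU_k^2\varepsilon_k^2\le\varepsilon_{k+1}/2$.

For case (3), place $k^{11}$ *attempts* in the second half of a trial interval. Their starting times $t_1$ are $(n_0+2000)T$ apart. An attempt *fails* if $b^{100}$ is free of level-$k$ damage from the beginning of the trial interval until $t_1+n_0T$, but $J$ is not tidy then.

Condition on the history up to time $t_1-1000T$. This determines the outcomes of the earlier attempts. We will show that the attempt fails with probability at most $1-q$, where $q>0$ depends only on $Q$. Case (3) then has probability at most $2(1-q)^{k^{11}}\le\varepsilon_{k+1}/2$, as required.

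*Predicting the events.* The level-$k$ events around time $t_1-1300T$ are already known. If they do not form an array, the attempt cannot fail. Otherwise, continue that array into the future. It predicts the $m\le C$ events to which Lemma 7.2 assigns coins. The desired coin of each is known at least $1000T$ in advance, because the prescription begins with a long pause. If damage makes the prescription undefined, let the desired coin be idle.

*Tracing the coins.* For each predicted event $\pi_k$, we define points $\pi_{k-1},\dots,\pi_\kappa$. Given $\pi_{j+1}=(p,t)$, continue the level-$j$ array seen near $p$ at time $t-T_{j+1}$. Let $\pi_j$ be the event of this array specified in Lemma 6.4(b). If no array is seen, use a fixed array instead.

Each $\pi_j$ is known at least $1000T_j$ before its own time. If $\pi_k=(x,t)$, then $\pi_\kappa$ lies in $[x,x+B_k)\times(t-T_k,t]$. So the $m$ physical points $\pi_\kappa$ are distinct, and each of them, with its desired coin, is known before that coin is tossed.

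Take the product of the factors $5\cdot\mathbf 1[\text{the coin at }\pi_\kappa\text{ is the desired one}]$ over those points that have already occurred. This is a martingale. Hence all $m$ physical coins have the desired values with probability $5^{-m}$.

*Transmission of the coins.* Suppose $\pi_{j+1}$ is an event in a quiet box. By Lemma 6.4(b), $\pi_j$ is then an event with the same coin. The box containing $\pi_{j+1}$ is known before its region begins. So the inductive assumption applies conditionally, and this box fails to be quiet with probability at most $\varepsilon_{j+1}+CU_j\varepsilon_j$.

Summing over all levels and all $m$ events gives at most $C\sum_{j\ge\kappa}U_j\varepsilon_j$. For large $\kappa$ this is below $5^{-m}/2$. So with probability at least $5^{-m}/2$, either there is level-$k$ damage during the attempt, or all prescribed coins occur. In both cases the attempt does not fail. ∎

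**Corollary 7.4.** Let $S$ be a finite set of boxes of level $k\le K$, of which $n(S)$ are damaged. In an $\varepsilon$-trajectory, for $0\le\mu\le k^9/2$,
$$\mathbb E\,e^{\mu n(S)}\le\exp\bigl(e^{-k^9/2}|S|+C\mu L/B_k\bigr).$$

*Proof.* At most $CL/B_k$ boxes are early. Any set $W$ of other boxes contains at least $|W|/C$ boxes with disjoint regions. By Lemmas 7.1 and 7.3, all of $W$ is damaged with probability at most $e^{-k^9|W|}$; on level $\kappa$ this follows directly from Definition 2.1. The boxes that are not early therefore contribute at most $\sum_{W\subset S}e^{(\mu-k^9)|W|}$. ∎

## 8 The tape

### 8.1 The effect of a guard

Assume the Tape Property on level $k$. A cycle is *clean* if it and the preceding cycle consist of lawful events.

In a clean cycle, each position of the territory is scanned, and it was also scanned in the preceding cycle. The flips at that position between the two scans, collected over all positions, form the *group* $G$ of the cycle. Different groups are disjoint. Let $\varphi$ be the vector of parities of $G$.

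Mark the quantities of the preceding cycle with a minus sign. The Tape Property gives $y=y^-+\psi^-+u^-+\varphi$, while $h=H(y^-+\psi^-+u^-)$. So the corrections of a clean cycle are exactly $\psi(H\varphi)$.

Call the group *cancelled* if $|G|\le k^8$ and $|\varphi|\le k^6$. By (4.1),
$$\psi=\varphi\ \text{ if $G$ is cancelled},\qquad|\psi|\le k^{-2}|G|\ \text{ otherwise}.\tag{8.1}$$

A lawful event in a cycle that is not clean is within two cycles of an end of a maximal run of lawful events of its cell. Each such end adjoins a damaged box, and each box adjoins a bounded number of ends. Consequently,
$$\text{cycles that are not clean make at most }Ck^6\text{ lawful toggles per nearby damaged box.}\tag{8.2}$$

### 8.2 Flips of the next level

Let $k<K$. A toggle by a level-$(k+1)$ event in a quiet box is *matched* with its service, given by Lemma 6.4(c). Let $\Phi^0$ consist of:

(a) the flips of $\Phi_k$ outside cancelled groups;

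(b) the toggles of lawful level-$k$ events, except the corrections of cancelled groups and the matched services;

(c) the unmatched toggles of lawful level-$(k+1)$ events.

Let $z^0$ be the tape of level $k+1$ formed with the flips $\Phi^0$. Suppose the Tape Property fails for $z^0$ at a command with address $a$ and time $t$. Then add the two flips $(a,t)$ and $(a,t+1)$, called a *repair*. A repair changes the tape only at $(a,t)$. The resulting multiset is $\Phi_{k+1}$, and the Tape Property holds on level $k+1$ by construction.

A box $b$ of level $k+1$ is *active* if its region contains more than $k^6$ flips of $\Phi_k$, or meets a damaged box of level $k$ or $k+1$. For a set $S$ of level-$k$ boxes, let $f_k(S)$ be the number of flips of $\Phi_k$ in them.

**Lemma 8.1 (Accounting).**

(a) At all times, $z_k$ and $z_{k+1}$ differ in at most $Ck^8L/B_k$ places.

(b) All flips of $\Phi_{k+1}$ lie in active boxes.

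(c) Let $S_0$ be a finite set of active boxes. Let $X$ count the flips of $\Phi_k$ in the union of their regions. Let $Y$ count the damaged boxes of levels $k$ and $k+1$ meeting that union. Then
$$f_{k+1}(S_0)\le(1+k^{-2})X+Ck^6Y+C|S_0|,\qquad X+k^6Y\ge k^6|S_0|/C.$$

*Proof.* By the definitions, $z_k(a,t)+z^0(a,t)$ is the parity of the number of the following items at position $a$ up to time $t$:

- the flips and corrections of cancelled groups;
- the matched toggles and their services.

A cancelled group contributes nothing outside its two cycles, by (8.1), and it touches at most $k^8$ positions. A matched pair contributes only between its two toggles. At any time, at most $CL/B_k$ groups, matched pairs and repairs are in progress. This proves (a).

Suppose $b$ is not active. Then all boxes of level $k+1$ meeting $b^{20}$ are quiet. All cycles meeting $b^{20}$ are clean, and their groups are cancelled. By Lemma 6.4(c), all services and all level-$(k+1)$ toggles in $b^5$ are matched. So $\Phi^0$ has no point in $b^5$.

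It remains to exclude repairs in $b$. Consider a command with address $a$ and time $t$, where $(a,t)$ or $(a,t+1)$ is in $b$. Let $t_a\in(t,t+T^*)$ be the time at which the serving cycle scans $a$. At that time, the only unfinished items at $a$ are the group of this cycle and the command itself. Therefore
$$z^0(a,t_a)=z_k(a,t_a)+\varphi(a)+u(a)=y(a)+\psi(a)+u(a),$$
which is the answer given. Also $z^0(a,t_a)=z^0(a,t)$, since there is no flip or level-$(k+1)$ toggle at $a$ in between. No repair is needed, which proves (b).

For (c), we count the sources of flips in $S_0$.

- Flips inherited from $\Phi_k$ number at most $X$.
- Corrections of groups that are not cancelled number at most $k^{-2}X$, by (8.1).
- Toggles in cycles that are not clean number at most $Ck^6Y$, by (8.2).
- Each box has at most $C$ services of clean cycles, unmatched toggles of level $k+1$, and repairs.

This gives the first inequality. The second holds because each flip or damaged box meets at most $C$ regions of level $k+1$. ∎

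### 8.3 The cost of a flip is bounded below

Put $\lambda_k=1+k^{-1/2}$ and $\gamma_k=\sum_{\kappa\le j<k}j^7/B_j$. The essential point of the next lemma is that $\lambda_k$ stays above 1 on all levels.

**Lemma 8.2 (Flips).** For every $k\le K$ and every finite set $S$ of level-$k$ boxes,
$$\mathbb E\exp\bigl(\lambda_kf_k(S)\bigr)\le\exp\bigl(e^{-k^3}|S|+\gamma_kL\bigr).$$

*Proof.* On level $\kappa$, a fault makes at most $B_\kappa$ flips. So the expectation is at most $(1+\varepsilon e^{2B_\kappa})^{|S|}$, which suffices.

Let $S$ have level $k+1$. Fix $S_0\subset S$, with $X$ and $Y$ as in Lemma 8.1. Suppose the active boxes of $S$ are exactly those of $S_0$. Multiply the first inequality of Lemma 8.1(c) by $\lambda_{k+1}$, and add the nonnegative quantity $k^{-2}(X+k^6Y-k^6|S_0|/C)$ to its right side. We get
$$\lambda_{k+1}f_{k+1}(S)\le(\lambda_{k+1}+3k^{-2})X+Ck^6Y-k^4|S_0|/C.\tag{8.3}$$

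Estimate the expected exponential of the right side by Hölder's inequality, with exponents $1+k^{-2}$ and $k^2+1$. At most $CU_k|S_0|$ boxes enter into $X$ and $Y$.

Since $(1+k^{-2})(\lambda_{k+1}+3k^{-2})\le\lambda_k$, the inductive assumption bounds the factor containing $X$ by $\exp(|S_0|+\gamma_kL)$.

For the factor containing $Y$, separate the two levels by the Cauchy–Schwarz inequality, and apply Corollary 7.4 with $\mu\le Ck^8$. This bounds the factor by $\exp(|S_0|+Ck^6L/B_k)$.

So the contribution of $S_0$ is at most $\exp(-k^4|S_0|/C+\gamma_{k+1}L)$. Summing over all $S_0\subset S$ gives
$$(1+e^{-k^4/C})^{|S|}e^{\gamma_{k+1}L}\le\exp\bigl(e^{-(k+1)^3}|S|+\gamma_{k+1}L\bigr).\qquad∎$$

## 9 The top level

Let $\mathcal C_L$ be the code of Lemma 4.1 for $k=K$, and put $\theta=\min(\theta_0,\delta/4)$.

**Lemma 9.1 (Main lemma).** Let the initial tape be $w\in\mathcal C_L$, with arbitrary control bits. With probability at least $1-te^{-N}$, the actual tape differs from $w$ in at most $2\theta B_K$ places during the first $t$ steps.

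*Proof.* By Lemma 8.1(a), the tapes $z_\kappa$ and $z_K$ always differ in at most
$$\sum_{k\ge\kappa}Ck^8L/B_k\le\theta B_K$$
places, since $L<QB_K$ and $\kappa$ is large. So it suffices to keep the distance $D$ between $z_K$ and $w$ at most $\theta B_K$.

Divide time into *epochs* of length $T_{K+1}$. An epoch is *calm* if it and its two neighbors contain no flip of $\Phi_K$ and no damaged box of level $K$.

*Calm epochs.* All cycles meeting a calm epoch are clean and have empty groups, so they make no corrections. Their snapshots are exact, and hence periodic with period $L<B_{K+1}$. Every live anchor is therefore blocked by its own translate, and every guard runs the corrector.

The corrector reads the true contents of $z_K$ on the territory, and these do not change before the service. So as long as $D\le\theta B_K$, every toggle in a calm epoch decreases $D$. If $D>0$ at the end of such an epoch, then some position was wrong throughout it. The cell whose territory contains that position has then decreased $D$ at least once.

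*An excursion.* Suppose $D$ first exceeds $\theta B_K$ at time $t^*$. Let $t_0$ be the last epoch boundary before $t^*$ at which $D=0$; time 0 is one such boundary. Let $m$ be the number of epochs that end in $(t_0,t^*)$. Consider the $m+3$ epochs beginning with the one before $t_0$. Let them contain $X$ flips of $\Phi_K$ and $Y$ damaged boxes of level $K$.

At most $3(X+Y)$ of the epochs meeting $(t_0,t^*]$ are not calm. During $(t_0,t^*]$, the distance $D$ can be increased by:

- at most $X$ flips;
- at most $X$ corrections in clean cycles, by (4.1);
- at most $CK^6Y$ toggles in other cycles, by (8.2);
- at most $C$ services of clean cycles in each epoch that is not calm.

Each calm epoch among the $m$ complete ones decreases $D$. Hence, for a constant $C_1$ depending only on $Q$,
$$C_1(X+K^6Y)\ge\theta B_K+m.\tag{9.1}$$

*Its probability.* For fixed $t_0$ and $m$, at most $CU_K(m+3)$ boxes are involved. Lemma 8.2, Corollary 7.4 and the Cauchy–Schwarz inequality give
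$$\mathbb E\,e^{(X+K^6Y)/2}\le\exp\bigl(Ce^{-K^3}U_K(m+3)+\gamma_KQB_K+CK^6\bigr).$$
For large $\kappa$, the exponent is at most $(\theta B_K+m)/4C_1$. By Markov's inequality, (9.1) has probability at most $\exp(-(\theta B_K+m)/4C_1)$.

The sum over $m$ is at most $C\exp(-\theta B_K/4C_1)$. Since $B_K>NB_\kappa/Q$, this is at most $e^{-N}$ for large $\kappa$ and all $N\geq1$. There are at most $t$ choices of $t_0$. ∎

*Proof of Theorem 2.2.* Let $q_i$ have all control bits 0 and all Data bits $i$. Let $\mathrm{Bit}$ be the majority of Data, with ties resolved as 0. The initial tape is a constant word, so Lemma 9.1 applies. A cell with the wrong $\mathrm{Bit}$ has at least $B_\kappa/2$ wrong Data bits. So there are at most $4\theta B_K/B_\kappa\le\delta N$ such cells. ∎

*Proof of Theorem 2.3.* The code $\mathcal C_L$ has at least $2^{\theta_0NB_\kappa}\ge2^N$ words. Assign distinct codewords to the messages. Let $\mathrm{Enc}$ write the codeword on the tape and set the control bits to 0. Let $\mathrm{Dec}$ return the message of the nearest assigned codeword. Codewords are more than $4\theta B_K$ apart, so Lemma 9.1 gives the result. ∎

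## 10 Some open problems

**Continuous time.** Our cells know the exact time displacements of their predecessors, and these are inherited from the synchronous bottom level. Does a lifetime $e^{cN}$ also hold for an interacting particle system with positive rates?

**Dependence on the noise.** Our estimate treats unlucky coins as damage, so it does not improve as $\varepsilon\to0$ with the rule fixed. Can one rule have lifetime $e^{cN}$ and also a probability of error per cell that tends to 0 with $\varepsilon$?

**Computation.** The tape here is only preserved. Can a ring of $N$ noisy cells carry out an arbitrary computation that uses space $\Omega(N)$, for $e^{\Omega(N)}$ steps?
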